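\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Delocalization at the band center]
{Delocalization at the band center of random hopping and random flux
models in every dimension}
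\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the nearest-neighbor Hamiltonian on \(\Z^d\) with independent
bounded hopping amplitudes and no potential. Examples are the Anderson
model with off-diagonal disorder and the random flux model. It has been
predicted since the 1970s that disorder of this kind cannot localize the
center of the band. For H\"older continuous hopping laws, in every
dimension and at every disorder strength, we prove that exponential and
subexponential dynamical localization fail in every neighborhood of zero
energy. More precisely, the time-averaged mean of
\(\exp\{(\log(1+|x|))^{1+\zeta}\}\) in the evolved state is unbounded for
every \(\zeta>0\). The main step shows that localization would force a
Wegner-type bound at zero energy. Approximate zero modes on the two
sublattices are certified by disjoint sets of edges, so Reimer's
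inequality gives a quadratic recursion for the density of states. The
resulting bound contradicts a parity identity on a torus with odd layers.
We also prove that moments of high order grow like a power of time
whenever the integrated density of states is H\"older continuous at zero.
\end{abstract}
\maketitle

\section{Introduction}

A strong i.i.d.\ potential with bounded density localizes every state of
the discrete Laplacian on \(\Z^d\). Fr\"ohlich and Spencer proved the
absence of diffusion \cite{FS}, and the fractional-moment method gives
exponential decay of the propagator, uniformly in time \cite{AM,Aiz}.
Multiscale analysis gives subexponential decay under more flexible
assumptions \cite{GK01}. In the opposite direction, a recent preprint
establishes absolutely continuous spectrum for \(d\ge3\) when the
potential is sufficiently weak \cite{OAI}.

Here the disorder is placed on the edges and there is no potential. The
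Hamiltonian then anticommutes with the sublattice parity, and the energy
zero plays a special role. In dimension one, Dyson found a singularity of
the density of states at this energy \cite{Dys}; see \cite{KV} for a proof
for general laws. Markovi\'c and Schulz-Baldes recently proved logarithmic
lower bounds on transport in finite chains \cite{MSB}.

In higher dimensions, Economou and Antoniou predicted in 1977 that
off-diagonal disorder of any strength leaves the band center of the cubic
lattice delocalized \cite{EA}. Transfer-matrix computations support this
prediction \cite{CRS}. In the plane, the work of Gade and Wegner predicts
a critical state at zero energy \cite{GW,Gad}, and the same is expected
for the random flux model \cite{Fur,AS}. Rigorous work on these models
has established localization near the spectral edges \cite{KN,KNNN,EH}.
We know of no earlier proof in dimension \(d\ge3\) that localization fails
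at the band center for arbitrary disorder strength.

A central difficulty is that the usual proofs of the Wegner estimate
break down at zero energy. We do not try to prove such an estimate
unconditionally. We derive one from the assumption of localization, and
then show that the two are incompatible. This gives the following
results.
\begin{enumerate}
\item For H\"older continuous hopping laws, subexponential dynamical
localization fails near zero energy, in every dimension and at every
disorder strength (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).
\item If all polynomial moments of the position stay bounded, then the
integrated density of states is almost H\"older continuous at zero
(Theorem~\ref{thm:wegner}).
\item For arbitrary bounded laws, H\"older continuity at zero forces
power-law transport, and the fractional moments of the Green function
cannot decay faster than every power (Theorem~\ref{thm:power}).
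\end{enumerate}

\subsection{Main results}

Fix \(d\ge1\), and let \(|x|\) be the \(\ell^1\) norm on \(\Z^d\). To each
edge \(e=\{x,x+e_j\}\) attach a complex random variable \(t_e\) with
\(|t_e|\le1\). Throughout, these variables are independent and the law of
\(t_e\) depends only on the direction \(j\). Define a self-adjoint
operator on \(\ell^2(\Z^d)\) by
\[
 H(x+e_j,x)=t_e,\qquad H(x,x+e_j)=\overline{t_e},
\]
with all other entries zero. Then \(\|H\|\le2d\), and the law of \(H\) is
translation invariant. The laws are \emph{H\"older continuous} if, for
some \(B<\infty\) and \(0<\beta\le1\),
\begin{equation}\label{eq:holder}
 \sup_{e}\,\sup_{\omega\in\C}\Pr(|t_e-\omega|\le r)\le Br^\beta
 \qquad(r>0).
\end{equation}

\subsubsection{Failure of dynamical localization}

A \emph{cutoff} is a bounded Borel function \(\chi:\R\to\R\) that equals
one in a neighborhood of zero. A \emph{weight} is a nondecreasing function
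\(w:[0,\infty)\to[1,\infty)\). Given a cutoff and a weight, set
\[
 \M_w(T)=\frac1T\int_0^\infty e^{-s/T}\,
 \E\sum_{x}w(|x|)\,
 \bigl|\langle\delta_x,e^{-isH}\chi(H)\delta_0\rangle\bigr|^2\dd s .
\]
We write \(\M_p\) when \(w(r)=(1+r)^p\). The definition gives
\begin{equation}\label{eq:monotone}
 \M_w(T')\le(T/T')\,\M_w(T)\qquad(T'\le T).
\end{equation}

\begin{theorem}[Delocalization at the band center]\label{thm:main}
Let \(d\ge1\) and assume \eqref{eq:holder}. Let \(\zeta>0\) and
\(w(r)=\exp\{(\log(1+r))^{1+\zeta}\}\). Then, for every cutoff,
\[
 \limsup_{T\to\infty}\M_w(T)=\infty .
\]
\end{theorem}

\begin{corollary}[No subexponential localization]\label{cor:main}
Assume \eqref{eq:holder}, and let \(I\) be an open interval containing
zero. There are no constants \(C,c,\zeta>0\) such that
\[
 \E\sup_{s\in\R}
 \bigl|\langle\delta_x,e^{-isH}\one_I(H)\delta_0\rangle\bigr|
 \le Ce^{-c|x|^\zeta}\qquad(x\in\Z^d).
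\]
\end{corollary}

Indeed, these amplitudes are at most one, so such a bound would make the
moments in Theorem~\ref{thm:main} bounded for \(\chi=\one_I\).

\begin{example}[Three models]
Condition \eqref{eq:holder} holds in each of the following cases.
\begin{enumerate}
\item The random flux model, where \(t_e\) is uniform on the unit circle.
\item The model of \cite{CRS}, where \(t_e\) is uniform on a real
interval. The bound \(|t_e|\le1\) is obtained by rescaling.
\item Logarithmic disorder, where \(-\log t_e\) is uniform on
\([0,\sigma]\) and \(\sigma\) is arbitrarily large.
\end{enumerate}
The laws may also differ between directions, so arbitrarily weakly coupled
chains and planes are included.
\end{example}

\subsubsection{The density of states and polynomial moments}

Write
\[
 N(\eta)=\E\langle\delta_0,\one_{[-\eta,\eta]}(H)\delta_0\rangle,
 \qquad G_\eta=(H-i\eta)^{-1}\qquad(\eta>0).
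\]
The next theorem is the main step in the proof of Theorem~\ref{thm:main}.

\begin{theorem}[Localization implies a Wegner-type bound]\label{thm:wegner}
Assume \eqref{eq:holder}. Suppose that, for some cutoff,
\(\sup_{T\ge1}\M_p(T)<\infty\) for every \(p>0\). Then, for every
\(0<\gamma<1\) and all sufficiently small \(\eta\),
\[
 N(\eta)\le\exp\{-|\log\eta|^\gamma\}.
\]
\end{theorem}

Our last result needs no regularity of the laws.

\begin{theorem}[Power-law bounds]\label{thm:power}
The following hold without assumption \eqref{eq:holder}.
\begin{enumerate}
\item Suppose that \(N(\eta)=O(\eta^\alpha)\) for some \(0<\alpha\le1\).
For every cutoff and every \(p>0\), there is \(c>0\) such that
\[
 \M_p(T)\ge c\,T^{\frac{\alpha p}{3d+6}-6}
 \qquad\text{for all large }T.
\]
\item If \(0<q\le1\) and \(p>16(d+2)/q\), then
\[
 \sup_{0<\eta\le1}\sum_x(1+|x|)^p\,\E|G_\eta(x,0)|^q=\infty .
\]
\end{enumerate}
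\end{theorem}

\begin{remark}[What remains open]
We do not prove unconditionally that some polynomial moment is unbounded.
Under \eqref{eq:holder}, Theorems~\ref{thm:wegner} and~\ref{thm:power}
leave only one way for all of them to be bounded: \(N\) would have to obey
every bound in Theorem~\ref{thm:wegner} and no H\"older bound. We also
make no claim about the spectral type, or about the interval of extended
states that is expected for \(d\ge3\).
\end{remark}

\begin{remark}[Necessity of translation invariance]
Let \(t_e\) be uniform on \([1/2,1]\) for the edges \(\{x,x+e_1\}\) with
\(x_1\) even, and uniform on \([0,1/(8d)]\) for all other edges. The first
family is a perfect matching. It contributes an operator with no spectrum
in \((-1/2,1/2)\), and the rest has norm at most \(1/4\). Hence \(H\) has
a gap at zero. Theorem~\ref{thm:main} thus fails if the law is invariant
only under a subgroup of index two.
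\end{remark}

\subsection{The disjoint-occurrence argument}

Two quantities carry the proof. The first is the smoothed local density of
states
\[
 \rho_\eta(x)=\eta^2\|G_\eta\delta_x\|^2\in(0,1],\qquad
 \bar\rho(\eta)=\E\rho_\eta(0).
\]
The second is the tail
\[
 \tau(R,\eta)=\eta^2\,\E\sum_{|x|\ge R}|G_\eta(x,0)|^2 .
\]

A parity argument shows that they cannot both be small
(Proposition~\ref{prop:parity}). If they were, the model on a torus of
size \(R\) would be invertible, with an inverse that depends locally on
the disorder. This inverse assigns an integer to each cross-section. Two
distant cross-sections would then give independent, identically
distributed integers whose sum is odd with high probability. That is
impossible.

Invertibility on the torus requires \(\bar\rho(\eta)\ll R^{-d}\). Even
exponential localization lets us compare the torus with \(\Z^d\) only for
\(\eta\ge e^{-cR}\). At that scale the general logarithmic modulus of
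continuity \cite{CS} would give only \(\bar\rho(\eta)\le C/R\). We
therefore need a much better bound.

To obtain it, we note that an eigenfunction with nonzero eigenvalue has
half of its mass on each sublattice. Under localization, an approximate
zero mode \(\psi\) on the even sites is thus accompanied by a nearby one,
\(\varphi\), on the odd sites (Lemma~\ref{lem:pairing}). A small-ball bound
for a single hopping amplitude shows that, with high probability,
\[
 |\psi(a)|\,|\varphi(b)|\le\eta^{1-\varepsilon}
 \qquad\text{on every relevant edge }\{a,b\}.
\]
Give each edge to the mode that is larger on it. Each mode then remains an
approximate zero mode, with precision about \(\sqrt\eta\), however the
edges given to the other mode are changed. The two modes occur disjointly,
and Reimer's inequality yields (Proposition~\ref{prop:disjoint})
\[
 \E[\rho_\eta(x)\rho_\eta(y)]
 \le4\bar\rho(\eta^{1/2-\varepsilon})^2+C\eta^{c}
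\]
for \(x\) even and \(y\) odd. Together with the pairing, this bounds
\(N(\eta)\) by nearly the square of \(N(\sqrt\eta)\). Iteration proves
Theorem~\ref{thm:wegner}.

\subsection{Related work}

The parity mechanism is known in physics. Brouwer, Mudry, Simons and
Altland found that chiral wires are critical at zero energy when the
number of channels is odd \cite{BMSA}. Fulga, van Heck, Edge and Akhmerov
argued that an average translation or reflection symmetry can prevent
localization, and they include systems with sublattice symmetry among
their examples \cite{FHEA}. Their argument takes for granted that an
insulator has a self-averaging integer invariant.
Proposition~\ref{prop:parity} is a quantitative version of this mechanism.
The passage from an almost idempotent matrix to an integer is familiar
from index theory \cite{ASS}.

Germinet, Klein and Schenker proved dynamical delocalization for random
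Landau Hamiltonians from a jump of the Hall conductance \cite{GKS}; see
\cite{PRR} for Chern insulators. The proof in \cite{GKS} uses the
characterization of slow transport in \cite{GK04}, for which a Wegner
estimate is an input. In our argument that estimate is a consequence of
localization. The equal weight of an eigenfunction on the two sublattices
also underlies the one-dimensional analysis in \cite{MSB}.

The inequality for disjoint occurrence was conjectured by van den Berg and
Kesten \cite{BK} and proved by Reimer \cite{Rei}. We integrate it over
level sets, in the spirit of the functional versions of Goldstein and
Rinott \cite{GR}.

\section{Proof of the density-of-states bound}

Constants \(C,c>0\) may change from line to line. They never depend on
\(\eta\), on the length scales \(r,R\), or on lattice sites. We take
\(0<\eta\le1\), and write \(\one_{\ge R}\) for the projection onto the
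sites with \(|x|\ge R\).

Call \(x\) even or odd according to the parity of \(x_1+\dots+x_d\), and
let \(\Gamma\) be multiplication by \((-1)^{x_1+\dots+x_d}\). Then
\(\Gamma H\Gamma=-H\). Define \(Q=\eta^2(H^2+\eta^2)^{-1}\), so that
\(0\le Q\le1\), \(\rho_\eta(x)=Q(x,x)\) and
\begin{equation}\label{eq:split}
 \eta G_\eta=\eta H(H^2+\eta^2)^{-1}+iQ .
\end{equation}
The first term on the right exchanges the two sublattices, and the second
preserves them. By the Cauchy--Schwarz inequality applied to
\(f(x)=\langle Q^{1/2}\delta_x,Q^{-1/2}f\rangle\),
\begin{equation}\label{eq:variational}
 |f(x)|^2\le\rho_\eta(x)\bigl(\|f\|^2+\eta^{-2}\|Hf\|^2\bigr)
 \qquad(f\in\ell^2(\Z^d)).
\end{equation}
The spectral theorem gives
\begin{equation}\label{eq:rhoN}
 \bar\rho(\eta)\le N(\tilde\eta)+(\eta/\tilde\eta)^2
 \qquad(\tilde\eta>0).
\end{equation}

\subsection{Consequences of bounded moments}

We first pass from the dynamics to the resolvent. A polynomial filter
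removes the energies at which the cutoff differs from one.

\begin{lemma}[Tail of the resolvent]\label{lem:tail}
For every cutoff there are \(C,c>0\) such that, for all weights \(w\) and
all \(R\ge1\),
\[
 \tau(R,\eta)\le\frac{2\M_w(1/\eta)}{w(R/2)}+Ce^{-cR}.
\]
\end{lemma}
\begin{proof}
Since \(G_\eta=i\int_0^\infty e^{-\eta s}e^{-isH}\dd s\), Jensen's
inequality gives
\begin{equation}\label{eq:jensen}
 \E\|\one_{\ge R/2}\,\eta G_\eta\chi(H)\delta_0\|^2
 \le\M_w(1/\eta)/w(R/2).
\end{equation}
Let \(n=\lfloor R/4\rfloor\), and put
\[
 \mathsf p(\lambda)=\left(\frac{4d^2-\lambda^2}{4d^2+\eta^2}\right)^n,
 \qquad
 \mathsf q(\lambda)=\frac{1-\mathsf p(\lambda)}{\lambda-i\eta}.
\]
Because \(\mathsf p(i\eta)=1\), both are polynomials of degree at most
\(R/2\). On \([-2d,2d]\) we have \(|\mathsf p|\le1\), and
\(|\mathsf p|\le Ce^{-cR}\) wherever \(\chi\ne1\). Decompose
\[
 \eta G_\eta=\eta\,\mathsf q(H)+\mathsf p(H)\,\eta G_\eta\chi(H)
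       +\mathsf p(H)\,\eta G_\eta(1-\chi(H)).
\]
Since \(H\) has range one, \(\one_{\ge R}\mathsf q(H)\delta_0=0\) and
\(\one_{\ge R}\mathsf p(H)=\one_{\ge R}\mathsf p(H)\one_{\ge R/2}\). The
last term has norm at most \(Ce^{-cR}\). Apply the decomposition to
\(\delta_0\) and use \eqref{eq:jensen}.
\end{proof}

The recursion will need a starting point. The following standard argument
\cite{DS} provides it.

\begin{lemma}[No atom at zero]\label{lem:atom}
Under \eqref{eq:holder}, \(N(\eta)\to0\) as \(\eta\downarrow0\), and
almost surely \(\delta_0\perp\ker H\).
\end{lemma}
\begin{proof}
Almost surely all \(t_e\) are nonzero. Let \(\Lambda=\{1,\dots,L\}^d\).
If \(H\psi=0\), the equation at \(y-e_1\) determines \(\psi(y)\) from
values at sites with smaller first coordinate. Hence \(\psi|_\Lambda\) is
determined by its values at the sites of \(\Lambda\) with \(x_1\le2\) or
with \(x_j\in\{1,L\}\) for some \(j\ge2\). There are at most
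\(2dL^{d-1}\) such sites. The projection \(\Pi_0\) onto \(\ker H\)
therefore satisfies
\[
 \tr(\one_\Lambda\Pi_0\one_\Lambda)
 \le\operatorname{rank}(\one_\Lambda\Pi_0)\le2dL^{d-1}.
\]
Taking expectations and letting \(L\to\infty\) gives \(\E\Pi_0(0,0)=0\),
which proves both claims.
\end{proof}

\begin{lemma}[Pairing of the sublattices]\label{lem:pairing}
Assume \eqref{eq:holder}, and suppose that
\(\M=\sup_{T\ge1}\M_w(T)<\infty\). If \(\chi=1\) on \([-\eta,\eta]\), then
for every \(r\ge1\),
\[
 N(\eta)\le8\sum_{x\text{ odd},\ |x|<r}\E[\rho_\eta(0)\rho_\eta(x)]
   +\frac{2\M}{w(r)} .
\]
\end{lemma}
\begin{proof}
Let \(\Pi_\lambda\) be the eigenprojection of \(H\) at \(\lambda\), and
let \(\Pi_{\rm c}\) be the projection onto the continuous subspace. By
Wiener's theorem, the time average of
\(|\langle\delta_x,e^{-isH}\chi(H)\delta_0\rangle|^2\) in the definition
of \(\M_w\) converges, as \(T\to\infty\), to
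\[
 \pi_x=\sum_\lambda\chi(\lambda)^2\,|\Pi_\lambda(x,0)|^2 .
\]
For each \(T\ge1\), these time averages sum to \(\|\chi(H)\delta_0\|^2\),
and the expected contribution of \(|x|\ge r\) is at most \(\M/w(r)\).
Bounded convergence on the finitely many sites \(|x|<r\) shows that
\[
 D:=\|\chi(H)\delta_0\|^2-\sum_{|x|<r}\pi_x
   =\|\chi(H)\Pi_{\rm c}\delta_0\|^2+\sum_{|x|\ge r}\pi_x
\]
satisfies \(\E D\le\M/w(r)\).

For \(\lambda\ne0\), the vectors \(\Pi_\lambda\delta_0\) and
\(\Gamma\Pi_\lambda\delta_0\) lie in the eigenspaces of \(\lambda\) and
\(-\lambda\), so they are orthogonal. Thus exactly half of
\(\|\Pi_\lambda\delta_0\|^2\) lies on the odd sites. By
Lemma~\ref{lem:atom}, \(\Pi_0\delta_0=0\). With
\(\Pi=\one_{[-\eta,\eta]}(H)\), we obtain
\begin{align*}
 \Pi(0,0)&=\|\Pi\,\Pi_{\rm c}\delta_0\|^2
   +2\sum_{x\text{ odd}}\sum_{|\lambda|\le\eta}|\Pi_\lambda(x,0)|^2\\
 &\le2D+2\sum_{x\text{ odd},\ |x|<r}\Pi(x,x)\,\Pi(0,0).
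\end{align*}
Here we used
\(|\Pi_\lambda(x,0)|^2\le\Pi_\lambda(x,x)\Pi_\lambda(0,0)\). Since
\(\Pi\le2Q\), taking expectations proves the lemma.
\end{proof}

\subsection{A small-ball bound on one edge}

The local density of states is unlikely to be large at both ends of an
edge.

\begin{lemma}[Product bound on an edge]\label{lem:edge}
Under \eqref{eq:holder}, for every edge \(e=\{a,b\}\) and every \(K>0\),
\[
 \Pr\bigl(\rho_\eta(a)\rho_\eta(b)>K^2\eta^2\bigr)\le BK^{-\beta}.
\]
\end{lemma}
\begin{proof}
Order the endpoints so that \(H(b,a)=t_e\). Let \(H'\) be the restriction
of \(H\) to \(\Z^d\setminus\{a,b\}\), and let \(v_a,v_b\) be the
restrictions of \(H\delta_a,H\delta_b\) to this set. These objects do not
depend on \(t_e\). The vectors \(v_a\) and \(v_b\) live on opposite
sublattices, and \eqref{eq:split} also holds for \(H'\). The Schur
complement formula therefore gives
\[
 \bigl(G_\eta|_{\{a,b\}}\bigr)^{-1}=
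 \begin{pmatrix}-iA_a&\overline{t_e-\omega}\\ t_e-\omega&-iA_b\end{pmatrix},
\]
where
\[
 A_y=\eta+\eta\langle v_y,(H'^2+\eta^2)^{-1}v_y\rangle>0,\qquad
 \omega=\langle v_b,H'(H'^2+\eta^2)^{-1}v_a\rangle .
\]
By \eqref{eq:split}, \(G_\eta(y,y)=i\rho_\eta(y)/\eta\). Inverting the
matrix yields
\[
 \rho_\eta(a)\rho_\eta(b)
 =\frac{\eta^2A_aA_b}{(A_aA_b+|t_e-\omega|^2)^2}
 \le\frac{\eta^2}{4|t_e-\omega|^2}.
\]
Since \(\omega\) is independent of \(t_e\), the claim follows from
\eqref{eq:holder}.
\end{proof}

\subsection{Disjoint occurrence of zero modes}

We use Reimer's inequality in the following form \cite{Rei}. Let \(F\) and
\(\mathcal E\) be finite sets, and equip \(F^{\mathcal E}\) with a product
probability measure. A set \(\mathcal E_1\subset\mathcal E\)
\emph{certifies} an event \(A\) at \(\sigma\) if every configuration that
agrees with \(\sigma\) on \(\mathcal E_1\) belongs to \(A\). Let
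\(A\mathbin\square A'\) be the set of configurations at which \(A\) and
\(A'\) are certified by disjoint sets. Then, for arbitrary events,
\begin{equation}\label{eq:reimer}
 \Pr(A\mathbin\square A')\le\Pr(A)\Pr(A').
\end{equation}

\begin{proposition}[Decorrelation of the sublattices]\label{prop:disjoint}
Assume \eqref{eq:holder}, and suppose that for every \(m>0\),
\begin{equation}\label{eq:polytail}
 \tau(R,\eta)\le C_mR^{-m}\qquad(R\ge1,\ 0<\eta\le1).
\end{equation}
Fix \(0<\varepsilon<1/4\). For all sufficiently small \(\eta\), uniformly
in even \(x\) and odd \(y\),
\[
 \E[\rho_\eta(x)\rho_\eta(y)]
 \le4\bar\rho(\eta^{1/2-\varepsilon})^2+C\eta^{\varepsilon\beta/2}.
\]
\end{proposition}
\begin{proof}
Write \(\rho=\rho_\eta\), \(\eta'=\eta^{1/2-\varepsilon}\) and
\(R=\eta^{-\varepsilon\beta/(2d)}\). Let \(\Lambda\) be the set of sites
at distance less than \(R\) from \(x\) or from \(y\), and let
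\(\mathcal E\) be the set of edges with an endpoint in \(\Lambda\). Then
\(|\mathcal E|\le C\eta^{-\varepsilon\beta/2}\). We write each edge as
\(\{a,b\}\), with \(a\) even and \(b\) odd.

\smallskip\noindent\textbf{1. Two approximate zero modes.}
Let \(\Omega\) be the event that
\begin{equation}\label{eq:good}
 \sqrt{\rho(a)\rho(b)}\le\eta^{1-\varepsilon}\quad(\{a,b\}\in\mathcal E),
 \qquad
 \|\one_{\Lambda^c}Q\delta_z\|\le\eta^2\quad(z=x,y).
\end{equation}
By \eqref{eq:split},
\(\|\one_{\Lambda^c}Q\delta_z\|\le\eta\|\one_{\Lambda^c}G_\eta\delta_z\|\).
Lemma~\ref{lem:edge}, Markov's inequality and \eqref{eq:polytail} with
large \(m\) give
\begin{equation}\label{eq:bad}
 \Pr(\Omega^c)\le|\mathcal E|\,B\eta^{\varepsilon\beta}
   +2\eta^{-4}\tau(R,\eta)\le C\eta^{\varepsilon\beta/2}.
\end{equation}
Define
\[
 \psi=\rho(x)^{-1/2}\,\one_\Lambda Q\delta_x,\qquad
 \varphi=\rho(y)^{-1/2}\,\one_\Lambda Q\delta_y .
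\]
The vector \(\psi\) lives on the even sites and \(\varphi\) on the odd
sites. Since \(0\le Q\le1\),
\[
 \|\psi\|\le1,\qquad|\psi(x)|^2=\rho(x),\qquad|\psi(a)|^2\le\rho(a).
\]
The identity \(H^2Q=\eta^2(1-Q)\) gives
\(\|HQ\delta_x\|^2\le\eta^2\rho(x)\). Moreover,
\(\rho(x)\ge\eta^2/(2d+1)^2\), because \(\|H\|\le2d\). On \(\Omega\) it
follows that
\[
 \|H\psi\|\le\eta+2d\,\eta^2\rho(x)^{-1/2}\le C\eta .
\]
The same bounds hold for \(\varphi\). By \eqref{eq:good}, on \(\Omega\) we
also have
\begin{equation}\label{eq:overlap}
 \sum_{\{a,b\}\in\mathcal E}|\psi(a)|\,|\varphi(b)|
 \le|\mathcal E|\,\eta^{1-\varepsilon}\le C\eta^{1-3\varepsilon/2}.
\end{equation}

\smallskip\noindent\textbf{2. Events on a finite product space.}
Choose a finite subset \(F\) of the closed unit disk and a Borel map
\(t\mapsto\hat t\) from the disk to \(F\) with \(|\hat t-t|\le\eta\). The
configuration \(\hat{\mathbf t}=(\hat t_e)_{e\in\mathcal E}\) has a
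product law on \(F^{\mathcal E}\). For \(\sigma\in F^{\mathcal E}\), let
\(H^\sigma\) be the hopping operator with amplitudes \(\sigma\) on
\(\mathcal E\) and zero elsewhere. Every \(f\) supported in \(\Lambda\)
satisfies
\begin{equation}\label{eq:round}
 \|(H^{\hat{\mathbf t}}-H)f\|\le2d\eta\|f\|.
\end{equation}
For \(z\in\{x,y\}\) and \(0<u<1\), let \(A_z(u)\) be the set of \(\sigma\)
for which some \(f\) supported in \(\Lambda\) satisfies
\[
 \|f\|\le1,\qquad|f(z)|^2>u,\qquad\|H^\sigma f\|\le\eta'/2 .
\]
If \(\hat{\mathbf t}\in A_z(u)\) and \(\eta\) is small, then
\(\|Hf\|\le\eta'\) by \eqref{eq:round}. Hence \(2\rho_{\eta'}(z)>u\) by
\eqref{eq:variational}, and so
\begin{equation}\label{eq:layer}
 \int_0^1\Pr\bigl(\hat{\mathbf t}\in A_z(u)\bigr)\dd u\le2\bar\rho(\eta').
\end{equation}

\smallskip\noindent\textbf{3. Disjoint certificates.}
Suppose that \(\Omega\) occurs, that \(\rho(x)>u\), and that
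\(\rho(y)>v\). Split the edges into
\[
 \mathcal E_1=\{\{a,b\}\in\mathcal E:|\psi(a)|\ge|\varphi(b)|\},\qquad
 \mathcal E_2=\mathcal E\setminus\mathcal E_1 .
\]
Let \(\sigma\) agree with \(\hat{\mathbf t}\) on \(\mathcal E_1\). Each
amplitude changes by at most two, and each site has \(2d\) neighbors.
Therefore, by \eqref{eq:overlap},
\[
 \|(H^\sigma-H^{\hat{\mathbf t}})\psi\|^2
 \le8d\sum_{\{a,b\}\in\mathcal E_2}|\psi(a)|^2
 \le8d\sum_{\{a,b\}\in\mathcal E_2}|\psi(a)|\,|\varphi(b)|
 \le C\eta^{1-3\varepsilon/2}.
\]
Together with \eqref{eq:round} and Step~1, this gives
\(\|H^\sigma\psi\|\le C\eta^{1/2-3\varepsilon/4}\le\eta'/2\) for small
\(\eta\). Thus \(\mathcal E_1\) certifies \(A_x(u)\) at
\(\hat{\mathbf t}\). On \(\mathcal E_1\) we have
\(|\varphi(b)|^2\le|\psi(a)|\,|\varphi(b)|\), so the same computation
shows that \(\mathcal E_2\) certifies \(A_y(v)\). By \eqref{eq:reimer},
\[
 \Pr\bigl(\Omega,\ \rho(x)>u,\ \rho(y)>v\bigr)
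 \le\Pr\bigl(\hat{\mathbf t}\in A_x(u)\bigr)
    \Pr\bigl(\hat{\mathbf t}\in A_y(v)\bigr).
\]
Integrate over \(u,v\in(0,1)\) and use \eqref{eq:layer}. Since
\(\rho\le1\), the contribution of \(\Omega^c\) is bounded by
\eqref{eq:bad}.
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
Lemma~\ref{lem:tail} gives \eqref{eq:polytail}. Fix \(0<\gamma<1\). Choose
\(\varepsilon\) small and then \(m\ge d\) large, so that
\(\theta=(1/2-\varepsilon)(1-\varepsilon)\) satisfies
\[
 \theta^{-\gamma}<\kappa<\frac{2m}{m+d}
\]
for some \(\kappa\). This is possible because \(2^\gamma<2\). By
\eqref{eq:rhoN},
\(\bar\rho(\eta^{1/2-\varepsilon})\le N(\eta^\theta)
+\eta^{2\varepsilon(1/2-\varepsilon)}\).
Combining this with Lemma~\ref{lem:pairing} and
Proposition~\ref{prop:disjoint}, we find \(c_0>0\) such that, for small
\(\eta\) and all \(r\ge1\),
\[
 N(\eta)\le Cr^dY+Cr^{-m},\qquad Y=N(\eta^\theta)^2+\eta^{c_0}.
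\]
By Lemma~\ref{lem:atom}, \(Y\to0\) as \(\eta\downarrow0\). The choice
\(r=Y^{-1/(m+d)}\) gives \(N(\eta)\le CY^{m/(m+d)}\).

Put \(n(k)=-\log N(e^{-k})\in[0,\infty]\). This function is nondecreasing
and tends to infinity. Hence the constant \(C\) can be absorbed, and there
is \(k_0>0\) such that \(n(\theta k_0)>0\) and
\[
 n(k)\ge\min\{\kappa\,n(\theta k),\,c_0k/4\}\qquad(k\ge k_0).
\]
Choose \(c_1>0\) so that \(n(k)\ge c_1k^\gamma\) on \([\theta k_0,k_0]\)
and \(c_0k/4\ge c_1k^\gamma\) for \(k\ge k_0\). Since
\(\kappa\theta^\gamma>1\), induction over the intervals
\([\theta^{-j}k_0,\theta^{-j-1}k_0]\) gives \(n(k)\ge c_1k^\gamma\) for
all \(k\ge k_0\). As \(\gamma<1\) was arbitrary, the factor \(c_1\) can be
dropped for large \(k\).
\end{proof}

\section{Proof of delocalization}

This section rests on the following estimate, which does not require
\eqref{eq:holder}.

\begin{proposition}[The parity obstruction]\label{prop:parity}
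There is \(R_0=R_0(d)\) with the following property. If \(R\ge R_0\) is an
integer, \(0<\eta\le R^{-d}\) and \(\bar\rho(\eta)\le R^{-d-1}\), then
\[
 \tau(R,\eta)+\tau(R,\eta^3)>\eta^{16}.
\]
\end{proposition}

Until the end of its proof, constants depend only on \(d\).

\subsection{A torus with odd layers}

Let \(\mathcal L\subset\Z^d\) be generated by \(8Re_1\) and the vectors
\((8R+1)(e_j-e_1)\), \(2\le j\le d\). Every nonzero vector of
\(\mathcal L\) has norm at least \(8R\). Put \(\T=\Z^d/\mathcal L\), and
let \(H_\T\) be the hopping operator on \(\T\) with independent amplitudes
having the same laws as before. The height \(x_1+\dots+x_d\) is well
defined on \(\T\) modulo \(8R\). Its level sets \(S_n\), \(n\in\Z/8R\Z\),
are the \emph{layers}. Each layer has
\[
 V=(8R+1)^{d-1}
\]
sites, and \(V\) is odd. Every edge joins two consecutive layers.

For \(x\in\T\), let \(B_R(x)\) be the closed ball of radius \(R\). It is
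isomorphic to the ball in \(\Z^d\), with the same law of amplitudes. Let
\(\mathcal G_\eta\) be the matrix whose column at \(x\) is
\[
 g_x=\bigl(H_\T|_{B_R(x)}-i\eta\bigr)^{-1}\delta_x,
\]
extended by zero. This column depends only on the edges inside
\(B_R(x)\). Write \(G^\T_\eta=(H_\T-i\eta)^{-1}\).

\begin{lemma}[Transfer to the torus]\label{lem:transfer}
For \(0<\eta\le1\),
\begin{align}
 \eta^2\,\E\|G^\T_\eta\|_\HS^2
 &\le CR^d\bigl(\bar\rho(\eta)+\eta^{-2}\tau(R,\eta)\bigr),
 \label{eq:transfer1}\\
 \E\|G^\T_\eta-\mathcal G_\eta\|_\HS^2
 &\le CR^d\eta^{-4}\tau(R,\eta).\label{eq:transfer2}
\end{align}
\end{lemma}
\begin{proof}
Fix \(x\in\T\) and identify \(B_R(x)\) with the ball about the origin in
\(\Z^d\). Couple \(H\) and \(H_\T\) so that they agree on this ball. Put
\[
 f=(1-\one_{\ge R})G_\eta\delta_0,\qquad
 \ell=\|\one_{\ge R}G_\eta\delta_0\|,
\]
so that \(\E\ell^2=\eta^{-2}\tau(R,\eta)\) and
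\(\|(H-i\eta)f-\delta_0\|\le(2d+1)\ell\). Since \(f\) is supported in the
ball of radius \(R-1\), the operators \(H\), \(H_\T\) and
\(H_\T|_{B_R(x)}\) all act on it in the same way. Their resolvents at
\(i\eta\) have norm at most \(1/\eta\). Hence
\[
 \|G^\T_\eta\delta_x-f\|\le C\ell/\eta,\qquad\|g_x-f\|\le C\ell/\eta .
\]
Also \(\eta^2\E\|f\|^2\le\bar\rho(\eta)\). Squaring, taking expectations
and summing over the \(8RV\le CR^d\) sites proves both bounds.
\end{proof}

\subsection{The integer of a cross-section}

For a matrix \(A\) on \(\T\), let \(A_{m,n}\) be its block from \(S_n\) to
\(S_m\). We abbreviate \((H_\T)_{m,n}\) to \(H_{m,n}\). These blocks vanish
unless \(m=n\pm1\), and they have norm at most \(d\).

\begin{lemma}[Conservation and integrality]\label{lem:integer}
Suppose that \(Z=H_\T^{-1}\) exists, and set
\(k_n=\Re\tr(H_{n,n+1}Z_{n+1,n})\). Then:
\begin{enumerate}
\item \(k_{n-1}+k_n=V\) for every \(n\).
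\item If \(\|Z-\mathcal G_\eta\|\le\delta\) for some \(\eta\), then
\(\dist(k_0,\Z)\le2d^2V\delta^2\).
\end{enumerate}
\end{lemma}
\begin{proof}
The diagonal blocks of \(H_\T Z=1\) read
\begin{equation}\label{eq:block}
 H_{n,n+1}Z_{n+1,n}+H_{n,n-1}Z_{n-1,n}=1 .
\end{equation}
Since \(H_\T\) and \(Z\) are Hermitian, the trace of the second term is
the complex conjugate of \(\tr(H_{n-1,n}Z_{n,n-1})\). Taking real parts of
traces proves (1).

For (2), let \(P=H_{0,1}Z_{1,0}\). The number of layers is even, so
\(\Gamma\) is defined on \(\T\) and anticommutes with \(Z\). Thus
\(Z_{m,0}=0\) for even \(m\). Define \(\Phi:\ell^2(S_0)\to\ell^2(\T)\) by
letting its block in layer \(m\) be \(Z_{m,0}\) for \(m=1,3,\dots,4R-1\),
and zero otherwise. By \(H_\T Z=1\), the operator \(H_\T\Phi\) vanishes
outside the layers \(0\) and \(4R\). Its blocks in these two layers are
\(P\) and \(H_{4R,4R-1}Z_{4R-1,0}\). The layer \(-1\) block of the
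identity \(\Phi=Z(H_\T\Phi)\) is therefore
\[
 0=Z_{-1,0}P+Z_{-1,4R}H_{4R,4R-1}Z_{4R-1,0}.
\]
Multiplying by \(H_{0,-1}\) and using \eqref{eq:block}, we obtain
\[
 (1-P)P=-H_{0,-1}Z_{-1,4R}H_{4R,4R-1}Z_{4R-1,0}.
\]
Both blocks of \(Z\) on the right join layers at distance \(4R-1>R\), and
the corresponding blocks of \(\mathcal G_\eta\) vanish. Hence
\(\|P-P^2\|\le d^2\delta^2\). Each of the \(V\) eigenvalues \(\mu\) of
\(P\) satisfies \(|\mu(1-\mu)|\le d^2\delta^2\), so it lies within
\(2d^2\delta^2\) of \(0\) or \(1\). Summing the eigenvalues proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parity}]
Suppose that \(\tau(R,\eta)+\tau(R,\eta^3)\le\eta^{16}\).

\smallskip\noindent\textbf{1. A local inverse.}
If \(H_\T\) has an eigenvalue in \([-\eta,\eta]\), then
\(\eta^2\|G_\eta^\T\|_\HS^2\ge1/2\). By \eqref{eq:transfer1}, this has
probability at most \(CR^d(R^{-d-1}+\eta^{14})\le C/R\). By
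\eqref{eq:transfer2} at \(\eta^3\),
\[
 \Pr\bigl(\|G^\T_{\eta^3}-\mathcal G_{\eta^3}\|>\eta\bigr)
 \le CR^d\eta^{-2}\eta^{-12}\eta^{16}\le C/R .
\]
Outside these two events, \(Z=H_\T^{-1}\) exists, and the resolvent
identity gives \(\|Z-G^\T_{\eta^3}\|\le\eta^3\eta^{-2}=\eta\). Thus, with
probability at least \(1-C/R\),
\begin{equation}\label{eq:localinverse}
 \|Z-\mathcal G_{\eta^3}\|\le2\eta\le2R^{-d}.
\end{equation}

\smallskip\noindent\textbf{2. Two independent integers.}
For every configuration, define
\[
 \tilde k_n=\Re\tr\bigl(H_{n,n+1}(\mathcal G_{\eta^3})_{n+1,n}\bigr),
 \qquad\nu_n=\lfloor\tilde k_n+\tfrac12\rfloor .
\]
The integer \(\nu_n\) depends only on the edges within the layers
\(n-R,\dots,n+R\). These sets of layers are disjoint for \(n=0\) and
\(n=4R+1\), so \(\nu_0\) and \(\nu_{4R+1}\) are independent. Translation
by \(e_1\) preserves the law of \(H_\T\) and maps \(S_n\) to \(S_{n+1}\),
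so they are identically distributed. If each is odd with probability
\(p_*\), then
\begin{equation}\label{eq:half}
 \Pr(\nu_0+\nu_{4R+1}\text{ is odd})=2p_*(1-p_*)\le\tfrac12 .
\end{equation}

On the event \eqref{eq:localinverse}, we have
\(|k_n-\tilde k_n|\le2dVR^{-d}\le C/R\) for every \(n\).
Lemma~\ref{lem:integer} gives \(\dist(k_0,\Z)\le C/R\). It also shows that
\(k_n\) has period two, whence \(k_{4R+1}=V-k_0\). For large \(R\),
rounding yields \(\nu_0+\nu_{4R+1}=V\), which is odd. This happens with
probability at least \(1-C/R\), contradicting \eqref{eq:half}.
\end{proof}

\subsection{Proofs of the transport theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the upper limit is finite. By \eqref{eq:monotone},
\(\sup_{T\ge1}\M_w(T)<\infty\). The weight grows faster than every power,
so Theorem~\ref{thm:wegner} applies. Choose \(\gamma<1\) with
\(\gamma(1+\zeta/2)>1\). For a large integer \(R\), put
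\[
 \eta=\exp\{-(\log R)^{1+\zeta/2}\}\le R^{-d}.
\]
By \eqref{eq:rhoN} and Theorem~\ref{thm:wegner},
\[
 \bar\rho(\eta)\le N(\sqrt\eta)+\eta
 \le\exp\{-2^{-\gamma}(\log R)^{\gamma(1+\zeta/2)}\}+\eta\le R^{-d-1}.
\]
By Lemma~\ref{lem:tail},
\[
 \tau(R,\eta)+\tau(R,\eta^3)
 \le C\exp\{-(\log(R/2))^{1+\zeta}\}+Ce^{-cR}\le\eta^{16}.
\]
For large \(R\) these bounds contradict Proposition~\ref{prop:parity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
For (1), a dyadic decomposition of the spectrum gives
\[
 \bar\rho(\eta)\le N(\eta)+\sum_{j\ge0}4^{-j}N(2^{j+1}\eta)
 \le C\eta^\alpha .
\]
Given a large \(T\), set \(\eta=T^{-1/3}\) and
\(R=\lfloor\eta^{-\alpha/(d+2)}\rfloor\). Then \(\eta\le R^{-d}\) and
\(\bar\rho(\eta)\le CR^{-d-2}\le R^{-d-1}\).
Proposition~\ref{prop:parity}, Lemma~\ref{lem:tail} and
\eqref{eq:monotone} give
\[
 T^{-16/3}<\tau(R,\eta)+\tau(R,\eta^3)
 \le CT^{2/3}\M_p(T)R^{-p}+Ce^{-cR}.
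\]
The last term is negligible, so \(\M_p(T)\ge cT^{-6}R^p\), as claimed.

For (2), suppose that the supremum is finite. Since
\(\eta|G_\eta(x,0)|\le1\), we have
\(\eta^2|G_\eta(x,0)|^2\le\eta^q|G_\eta(x,0)|^q\). Hence
\(\bar\rho(\eta)\le C\eta^q\) and \(\tau(R,\eta)\le CR^{-p}\) for all
\(0<\eta\le1\). Take \(\eta=R^{-(d+2)/q}\) with \(R\) a large integer. The
hypotheses of Proposition~\ref{prop:parity} hold, and it gives
\(R^{-16(d+2)/q}\le CR^{-p}\). This is impossible when \(p>16(d+2)/q\).
\end{proof}

\begin{thebibliography}{BMSA98}

\bibitem[Aiz94]{Aiz} M.~Aizenman, \emph{Localization at weak disorder: some
elementary bounds}, Rev. Math. Phys. \textbf{6} (1994), 1163--1182.

\bibitem[AM93]{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large
disorder and at extreme energies: an elementary derivation}, Comm. Math.
Phys. \textbf{157} (1993), 245--278.

\bibitem[AS99]{AS} A.~Altland and B.~D.~Simons, \emph{Effective field theory
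of the random flux model}, arXiv:cond-mat/9909152.

\bibitem[ASS94]{ASS} J.~Avron, R.~Seiler and B.~Simon, \emph{The index of a
pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem[BK85]{BK} J.~van den Berg and H.~Kesten, \emph{Inequalities with
applications to percolation and reliability}, J. Appl. Probab. \textbf{22}
(1985), 556--569.

\bibitem[BMSA98]{BMSA} P.~W.~Brouwer, C.~Mudry, B.~D.~Simons and A.~Altland,
\emph{Delocalization in coupled one-dimensional chains}, Phys. Rev. Lett.
\textbf{81} (1998), 862--865.

\bibitem[CRS99]{CRS} P.~Cain, R.~A.~R\"omer and M.~Schreiber, \emph{Phase
diagram of the three-dimensional Anderson model of localization with random
hopping}, arXiv:cond-mat/9908255.

\bibitem[CS83]{CS} W.~Craig and B.~Simon, \emph{Log H\"older continuity of
the integrated density of states for stochastic Jacobi matrices}, Comm.
Math. Phys. \textbf{90} (1983), 207--218.

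\bibitem[DS84]{DS} F.~Delyon and B.~Souillard, \emph{Remark on the continuity
of the density of states of ergodic finite difference operators}, Comm.
Math. Phys. \textbf{94} (1984), 289--291.

\bibitem[Dys53]{Dys} F.~J.~Dyson, \emph{The dynamics of a disordered linear
chain}, Phys. Rev. \textbf{92} (1953), 1331--1338.

\bibitem[EA77]{EA} E.~N.~Economou and P.~D.~Antoniou, \emph{Localization and
off-diagonal disorder}, Solid State Commun. \textbf{21} (1977), 285--288.

\bibitem[EH11]{EH} L.~Erd\H{o}s and D.~Hasler, \emph{Anderson localization
for random magnetic Laplacian on \(\Z^2\)}, arXiv:1101.2139.

\bibitem[FS83]{FS} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of diffusion
in the Anderson tight binding model for large disorder or low energy},
Comm. Math. Phys. \textbf{88} (1983), 151--184.

\bibitem[FHEA14]{FHEA} I.~C.~Fulga, B.~van Heck, J.~M.~Edge and
A.~R.~Akhmerov, \emph{Statistical topological insulators}, Phys. Rev. B
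\textbf{89} (2014), 155424.

\bibitem[Fur99]{Fur} A.~Furusaki, \emph{Anderson localization due to a random
magnetic field in two dimensions}, Phys. Rev. Lett. \textbf{82} (1999),
604--607.

\bibitem[Gad93]{Gad} R.~Gade, \emph{Anderson localization for sublattice
models}, Nuclear Phys. B \textbf{398} (1993), 499--515.

\bibitem[GW91]{GW} R.~Gade and F.~Wegner, \emph{The \(n=0\) replica limit of
\(U(n)\) and \(U(n)/SO(n)\) models}, Nuclear Phys. B \textbf{360} (1991),
213--218.

\bibitem[GK01]{GK01} F.~Germinet and A.~Klein, \emph{Bootstrap multiscale
analysis and localization in random media}, Comm. Math. Phys. \textbf{222}
(2001), 415--448.

\bibitem[GK04]{GK04} F.~Germinet and A.~Klein, \emph{A characterization of
the Anderson metal-insulator transport transition}, Duke Math. J.
\textbf{124} (2004), 309--350.

\bibitem[GKS07]{GKS} F.~Germinet, A.~Klein and J.~H.~Schenker,
\emph{Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math.
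\textbf{166} (2007), 215--244.

\bibitem[GR07]{GR} L.~Goldstein and Y.~Rinott, \emph{Functional BKR
inequalities, and their duals, with applications}, J. Theoret. Probab.
\textbf{20} (2007), 275--293.

\bibitem[KN03]{KN} F.~Klopp and S.~Nakamura, \emph{A note on Anderson
localization for the random hopping model}, J. Math. Phys. \textbf{44}
(2003), 4975--4980.

\bibitem[KNNN03]{KNNN} F.~Klopp, S.~Nakamura, F.~Nakano and Y.~Nomura,
\emph{Anderson localization for 2D discrete Schr\"odinger operators with
random magnetic fields}, Ann. Henri Poincar\'e \textbf{4} (2003), 795--811.

\bibitem[KV17]{KV} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random
Schroedinger operators and Novikov--Shubin invariants of groups}, Comm.
Math. Phys. \textbf{352} (2017), 905--933.

\bibitem[MSB26]{MSB} D.~Markovi\'c and H.~Schulz-Baldes, \emph{Logarithmic
transport at topological phase transitions of one-dimensional chiral quantum
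systems}, arXiv:2609.28688.

\bibitem[Ope26]{OAI} OpenAI, \emph{Absolutely continuous spectrum for
weak-disorder Anderson models in dimensions at least three}, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem[PRR26]{PRR} G.~Panati, C.~Rojas-Molina and V.~Rossi,
\emph{Dynamical delocalization in disordered 2D Chern insulators},
arXiv:2604.27194.

\bibitem[Rei00]{Rei} D.~Reimer, \emph{Proof of the van den Berg--Kesten
conjecture}, Combin. Probab. Comput. \textbf{9} (2000), 27--32.

\end{thebibliography}
\end{document}
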